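\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{{\underline p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\newcommand{\BMO}{\textnormal{BMO}}
\newcommand{\VMO}{\textnormal{VMO}}
\newcommand{\MO}{\textnormal{MO}}

\begin{document}

\title[The Bergman projection on symmetric domains]{The Bergman Projection and its Commutators on Symmetric Domains: the Sharp $L^p$ Range in Tube Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

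\begin{abstract}
We determine all exponents $1<p,q<\infty$ for which the weighted Bergman projection of the tube over a homogeneous cone is bounded on the mixed norm space $L^{p,q}$. For symmetric cones this proves, in every rank, the conjecture of B\'ekoll\'e, Bonami, Garrig\'os, Ricci and Sehba. In particular, the Bergman projection $P$ of an irreducible bounded symmetric domain of tube type, of dimension $n$ and rank $r\ge2$, is bounded on $L^p$ if and only if $\frac{3n-r}{2n}<p<\frac{3n-r}{n-r}$. Throughout this range we characterize boundedness (resp., compactness) of $[b,P]$ by a BMO (resp., VMO) condition on $b$. The characterization comes from a principle valid on all bounded convex domains and on strongly pseudoconvex domains of class $C^2$. Our main tool is a decoupling inequality for cones of arbitrary rank, which we derive from the Bourgain--Demeter theorem.
\end{abstract}

\maketitle

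\section{Introduction}

The Bergman projection $P$ of a domain $D\subset\C^n$ sends a function in $L^2(D)$ to the nearest element of the subspace $A^2(D)$ of holomorphic functions. Two questions about it are basic. For which $p$ is $P$ bounded on $L^p(D)$? For which symbols $b$ is the commutator $[b,P]$ bounded, or compact, on $L^p(D)$? On strongly pseudoconvex domains of class $C^2$, the first was answered by Lanzani and Stein \cite{LS12} and the second by Hu, Huo, Lanzani, Palencia and Wagner \cite{HHLPW}.

Here we take up both questions for the classical domains with singular boundary, the bounded symmetric domains of higher rank. The difficulty is of a different nature in the two settings.
\begin{itemize}
\item On a strongly pseudoconvex domain of class $C^2$, the projection can be compared with explicit integral operators. These remain bounded on every $L^p$, $1<p<\infty$, when their kernels are replaced by their absolute values.
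\item On a symmetric domain of higher rank the Bergman kernel $K$ is explicit, but its size does not decide the problem. The range of exponents for $P$ is larger than that for the kernel $|K|$, and it is governed by oscillation.
\end{itemize}

Let us recall what is known. Write $p'$ for the conjugate exponent and $p^*=\max\{p,p'\}$. An irreducible symmetric domain of tube type is biholomorphic to a tube $T_\Omega=\R^n+i\Omega$ over a symmetric cone, such as the cone of positive definite Hermitian matrices. Let $r\ge2$ be its rank and put $m=n/r-1$.
\begin{enumerate}
\item[(i)] The operator with kernel $|K|$ is bounded on $L^p(T_\Omega)$ exactly when $p^*<2+1/m$ (see \cite{BB95,BBGR04}).
\item[(ii)] The projection is bounded if $p^*<3+1/m$ and unbounded if $p^*\ge3+2/m$ (see \cite{BB95,BBPR01,BBGR04}).
\item[(iii)] The second threshold is conjectured to be the true one. A weighted form of the conjecture is stated in \cite{BBGRS10}, and the corresponding necessary conditions for mixed norms are in \cite{BBGR04}.
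\item[(iv)] For $r=2$ the conjecture follows from the decoupling theorem of Bourgain and Demeter \cite{BD15} for the light cone (see \cite{BN15,BGN19}).
\end{enumerate}
To our knowledge the gap in (ii) had not been closed for any irreducible symmetric cone of rank at least three. Partial results for homogeneous cones and Siegel domains are in \cite{NT11,BGN19,CP23}.

As for commutators, B\'ekoll\'e, Berger, Coburn and Zhu \cite{BBCZ90} proved the BMO and VMO characterizations on symmetric domains for $p=2$. Zimmer \cite{Zi23} studied Hankel operators, again for $p=2$, on a class that includes all bounded convex domains. Other exponents were treated on the ball in \cite{Zh92} and on strongly pseudoconvex $C^2$ domains in \cite{HHLPW}.

\medskip

Our approach rests on two observations.
\begin{itemize}
\item[(1)] The boundary of a cone of rank $r$ has many singular strata, but the cone can be decoupled \emph{one row of the Cholesky factorization at a time}. Once the first $k-1$ rows are localized and normalized, the $k$-th row describes a compact family of elliptic paraboloids. The $k$-th pivot therefore costs only the Bourgain--Demeter exponent for the length of its own row (Theorem \ref{decoupling}). The longest row alone restricts the exponents, and for that row the restriction is necessary.
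\item[(2)] Commutator bounds need no off-diagonal information about $K$. It is enough to interpolate an $L^s$ bound for $P$ with a weighted $L^2$ bound that comes from a spectral gap.
\end{itemize}

Our first result concerns any \emph{homogeneous cone} $\Omega\subset\R^n$, that is, an open convex cone containing no line whose linear automorphisms act transitively. In Section \ref{cones} we attach to $\Omega$ a number $m\ge0$ and a positive function $\Delta$. For an irreducible symmetric cone these are $n/r-1$ and the determinant. Given $\gamma>-1$, let $L^{p,q}_\gamma$ be the space of functions on $T_\Omega$ with
\[
\|F\|_{L^{p,q}_\gamma}^q=\int_\Omega\|F_y\|_{L^p(\R^n)}^q\,\Delta(y)^\gamma\,dy<\infty,\qquad F_y(x)=F(x+iy).
\]
Let $P_\gamma$ be the orthogonal projection of $L^{2,2}_\gamma$ onto its holomorphic subspace. For $\mu\ge0$ set
\[
\kappa_\mu(p)=\max\Big\{\frac\mu p,\ \frac\mu2,\ \mu-\frac{\mu+1}p\Big\}.
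\]

\begin{thm}\label{tube}
Let $\Omega$ be a homogeneous cone, $\gamma>-1$ and $1<p,q<\infty$. Then $P_\gamma$ is bounded on $L^{p,q}_\gamma$ if and only if
\begin{equation}\label{condition}
q\,\kappa_m(p)<2m+1+\gamma\qquad\text{and}\qquad q'\,\kappa_m(p')<2m+1+\gamma .
\end{equation}
In particular, the Bergman projection is bounded on $L^p(T_\Omega)$ if and only if $p^*<3+2/m$.
\end{thm}

Bounded symmetric domains are always taken in their Harish-Chandra realization, which is convex and circular.

\begin{thm}\label{symmetric}
Let $D$ be an irreducible bounded symmetric domain of rank $r\ge2$ and characteristic multiplicity $a$, and put
\[
p_D=3+\frac4{a(r-1)} .
\]
Then $P$ is bounded on $L^p(D)$ if $p^*<p_D$. If $D$ is of tube type, then $p_D=\frac{3n-r}{n-r}$ and this condition is also necessary.
\end{thm}

For example, on the unit ball of $3\times3$ complex matrices the exact range is $4/3<p<4$. Size estimates give $5/3<p<5/2$, and (ii) gives $7/5<p<7/2$. We do not determine the exact range for domains that are not of tube type.

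The commutator theorem holds on the \emph{admissible} domains of Definition \ref{admissible}. They include all bounded convex domains, with no boundary regularity, and all bounded strongly pseudoconvex domains of class $C^2$. The spaces $\BMO^q$ and $\VMO^q$ are defined by $L^q$ mean oscillation over Bergman or Kobayashi balls of a fixed radius (Section \ref{bmo}).

\begin{thm}\label{commutator}
Let $D$ be admissible and $1<p<\infty$. If $p\ne2$, assume that $P$ is bounded on $L^s(D)$ for some $s\in(p^*,\infty)$. Then, for $b\in L^1_{\rm loc}(D)$:
\begin{enumerate}
\item $[b,P]$ is bounded on $L^p(D)$ if and only if $b\in\BMO^{p^*}$, and its norm is comparable to $\|b\|_{\BMO^{p^*}}$;
\item $[b,P]$ is compact on $L^p(D)$ if and only if $b\in\VMO^{p^*}$.
\end{enumerate}
\end{thm}

In view of \cite{LS12}, this contains Theorems 1.1 and 1.2 of \cite{HHLPW}, with a single exponent in place of an interval. On symmetric domains it yields the following.

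\begin{cor}\label{final}
Let $D$ be as in Theorem \ref{symmetric} and $1<p<\infty$. If $p^*<p_D$, both conclusions of Theorem \ref{commutator} hold. If $D$ is of tube type and $p^*\ge p_D$, then $[b,P]$ is unbounded on $L^p(D)$ for some $b\in L^\infty(D)$.
\end{cor}

Several steps adapt known arguments. The reduction of Theorem \ref{tube} to a Littlewood--Paley inequality and the three examples behind the necessity come from \cite{BBGR04}. The iteration in Lemma \ref{row} is the one of Pramanik and Seeger \cite{PS07}; see also \cite{GS10} and \cite[Section 8]{BD15}. The passages to bounded domains and to Siegel domains follow ideas of \cite{BB95} and \cite{BGN19}.

Section 2 collects the facts we need on cones, the Bergman metric and mean oscillation. Section 3 contains the decoupling inequality. Theorems \ref{tube} and \ref{symmetric} are proved in Section 4, and the results on commutators in Section 5.

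\section{Preliminaries}

The \emph{spectrum} of a function is the support of its Fourier transform, and $\Op(\psi)$ is the Fourier multiplier with symbol $\psi$. The $L^p$ operator norm of $\Op(\psi)$ does not change when $\psi$ is composed with an invertible linear map.

\subsection{Homogeneous Cones and Their Whitney Cells}\label{cones}
Let $\Gamma$ be the open dual cone of $\Omega$; it is again homogeneous. We use Vinberg's structure theory \cite{Vi63} in the matrix form due to Ishi \cite{Is06}; see also \cite[Section 3]{GI14}. It provides positive integers $N_1,\dots,N_r$ and linear spaces $V_{lk}$ of real $N_l\times N_k$ matrices, $k<l$, satisfying
\begin{equation}\label{axioms}
V_{lk}V_{kj}\subset V_{lj},\quad V_{lj}V_{kj}^\top\subset V_{lk}\quad(j<k<l),\qquad AA^\top\in\R I\quad(A\in V_{lk}),
\end{equation}
such that the following hold after a linear change of variables.
\begin{itemize}
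\item Let $V$ be the space of symmetric block matrices whose diagonal blocks are scalar and whose $(l,k)$ block lies in $V_{lk}$ for $k<l$. Then $\Gamma$ is the set of positive definite elements of $V$.
\item Let $H$ be the group of lower triangular block matrices $t$ with diagonal blocks $t_kI$, $t_k>0$, and $(l,k)$ block in $V_{lk}$. Then $H$ acts simply transitively on $\Gamma$ by $t\cdot\xi=t\xi t^\top$.
\item Define $y_t\in V^*$ by $\langle y_t,\xi\rangle=\tr(t\cdot\xi)$. Then $t\mapsto y_t$ is a diffeomorphism of $H$ onto $\Omega$.
\end{itemize}
For $\xi\in\Gamma$, let $t_\xi\in H$ be its Cholesky factor, so that $\xi=t_\xi\cdot I$. The \emph{pivots} of $\xi$ are the numbers $\delta_k(\xi)=(t_\xi)_k^2$. For $\beta\in\R^r$ we write
\[
\delta^\beta=\prod_k\delta_k^{\beta_k},\qquad\chi^\beta(t)=\prod_kt_k^{2\beta_k},\qquad\text{so that}\qquad\delta^\beta(t\cdot\xi)=\chi^\beta(t)\,\delta^\beta(\xi).
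\]
A scalar added to a vector is added to each component. We set
\[
m_k=\frac12\sum_{j<k}\dim V_{kj},\qquad m_k^*=\frac12\sum_{l>k}\dim V_{lk},\qquad\tau_k=1+m_k+m_k^*,
\]
and we define
\[
m=\max_km_k,\qquad\Delta(y_t)=(t_1\cdots t_r)^2 .
\]
The linear map $\xi\mapsto t\cdot\xi$ has determinant $\chi^\tau(t)$, as one sees by factoring $t$ into a diagonal and a unipotent matrix.

For an irreducible symmetric cone all $V_{lk}$ have the same dimension $a$. Then $\tau_k=n/r$ and $m=a(r-1)/2=n/r-1$. In this case $\Delta$ is a constant multiple of the Jordan determinant, because the two functions transform alike under $H$ (see \cite{FK94}).

\begin{lemma}\label{longest}
If $m_k=m$, then $m_k^*=0$.
\end{lemma}

\begin{proof}
Suppose $0\ne A\in V_{lk}$ for some $l>k$. If $0\ne B\in V_{kj}$, then $ABB^\top A^\top$ is a nonzero multiple of $I$ by \eqref{axioms}. Hence $B\mapsto AB$ embeds $V_{kj}$ in $V_{lj}$ for each $j<k$. This gives $m_l\ge m_k+\frac12$, which is impossible.
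\end{proof}

We give $\Gamma$ the Thompson metric
\[
d(\xi,\eta)=\min\{R\ge0:\ e^{-R}\eta\le\xi\le e^R\eta\},
\]
whose open balls $B(\xi,R)$ serve as Whitney cells. This metric is $H$-invariant, and its closed balls are compact. Consequently the trace and the pivots vary by bounded factors on balls of a fixed radius. We call $\Lambda\subset\Gamma$ \emph{separated} if distinct points of $\Lambda$ are at distance at least $1$. A ball of radius $R$ contains $O_R(1)$ points of such a set.

Let $dt$ be Lebesgue measure in the entries of $t$. Counting the entries in each row and column shows that left and right Haar measures on $H$ are
\[
d_Lt=\prod_kt_k^{-1-2m_k}\,dt,\qquad d_Rt=\prod_kt_k^{-1-2m_k^*}\,dt .
\]

\begin{lemma}\label{gamma}
Let $c>0$ and $\beta\in\R^r$.
\begin{enumerate}
\item If $\beta_k>m_k^*$ for all $k$, then $\int_H\delta^\beta(t\cdot\xi)\,e^{-c\tr(t\cdot\xi)}\,d_Rt$ is finite and independent of $\xi\in\Gamma$.
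\item If $\beta_k>m_k$ for all $k$, then $\sum_{\lambda\in\Lambda}\delta^\beta(\lambda)\,e^{-c\tr\lambda}$ is bounded uniformly over separated sets $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), right invariance reduces us to $\xi=I$. Since $\tr(t\cdot I)=|t|^2$ is the squared Euclidean norm of $t$, the integral is a product of convergent Gaussian and Gamma integrals. In (2), the balls $B(\lambda,\frac12)$ are disjoint and have equal invariant measure. The sum is therefore at most a constant times $\int_H\chi^\beta(t)e^{-c|t|^2/2}\,d_Lt$, which converges for the same reason.
\end{proof}

Fix a maximal separated set $\Lambda_*$ and a nonnegative $\phi\in C_c^\infty(B(I,2))$ equal to $1$ on $B(I,1)$. Put $\phi_\lambda(\xi)=\phi(t_\lambda^{-1}\cdot\xi)$ and
\[
\psi_\lambda=\phi_\lambda\Big(\sum_{\mu\in\Lambda_*}\phi_\mu^2\Big)^{-1/2},\qquad\lambda\in\Lambda_* .
\]
Then $\sum\psi_\lambda^2=1$ on $\Gamma$, and the functions $\eta\mapsto\psi_\lambda(t_\lambda\cdot\eta)$ form a bounded subset of $C_c^\infty(B(I,2))$.

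\begin{lemma}\label{multiplier}
Let $M^\beta_{t,\lambda}(\xi)=\delta^\beta(t\cdot\xi)\,e^{-\tr(t\cdot\xi)}\,\psi_\lambda(\xi)$. For all $t\in H$, $\lambda\in\Lambda_*$ and $1\le p\le\infty$,
\[
\|\Op(M^\beta_{t,\lambda})\|_{L^p\to L^p}\le C_\beta\,\delta^\beta(t\cdot\lambda)\,e^{-\tr(t\cdot\lambda)/10}.
\]
\end{lemma}

\begin{proof}
With $\xi=t_\lambda\cdot\eta$ and $u=tt_\lambda$, the symbol becomes $\chi^\beta(u)\delta^\beta(\eta)e^{-\tr(u\cdot\eta)}\psi_\lambda(t_\lambda\cdot\eta)$. The linear form $\eta\mapsto\tr(u\cdot\eta)$ has norm $O(|u|^2)$ and is at least $e^{-2}|u|^2$ on $B(I,2)$. So each derivative of the symbol is $O(\chi^\beta(u)e^{-|u|^2/10})$, and the same bound holds for the $L^1$ norm of its inverse Fourier transform. Finally, $u\cdot I=t\cdot\lambda$.
\end{proof}

\subsection{The Bergman Projection of a Tube}
Put $\nu=\tau+\gamma$. Right translation by $u\in H$ acts on $y_t$ as a linear map of determinant $\chi^\tau(u)$. Hence, up to a constant factor,
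\begin{equation}\label{measure}
\Delta(y)^\gamma\,dy=\chi^\nu(t)\,d_Rt,\qquad y=y_t .
\end{equation}
By Lemma \ref{gamma}(1), $\int_\Omega e^{-2\langle y,\xi\rangle}\Delta(y)^\gamma dy$ is a constant multiple of $\delta^{-\nu}(\xi)$ for $\xi\in\Gamma$. It diverges for $\xi\notin\overline\Gamma$. By the Paley--Wiener theorem, $F\in L^{2,2}_\gamma$ is holomorphic exactly when $\widehat{F_y}(\xi)=e^{-\langle y,\xi\rangle}g(\xi)$ for some $g$ vanishing off $\Gamma$. Thus $P_\gamma$ acts at each frequency as a projection of rank at most one:
\begin{equation}\label{formula}
\widehat{(P_\gamma F)_y}(\xi)=c_\gamma\one_\Gamma(\xi)\,e^{-\langle y,\xi\rangle}\int_H\delta^\nu(t\cdot\xi)\,e^{-\tr(t\cdot\xi)}\,\widehat{F_{y_t}}(\xi)\,d_Rt .
\end{equation}

\subsection{Admissible Domains and the Bergman Metric}
The rest of this section is used only for commutators. Let $\B$ be the unit ball of $\C^n$. The next definition is the uniform squeezing property together with a bound on the distortion of volume.

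\begin{defin}\label{admissible}
A bounded domain $D$ is \emph{admissible} if there is $c\in(0,1)$ with the following property. For every $\zeta\in D$ there is an injective holomorphic map $\varphi_\zeta:D\to\B$ with $\varphi_\zeta(\zeta)=0$ and $\varphi_\zeta(D)\supset c\B$, whose Jacobian $J_\zeta=\det\varphi_\zeta'$ satisfies
\[
c\le|J_\zeta(z)/J_\zeta(\zeta)|\le1/c\qquad\text{whenever }|\varphi_\zeta(z)|<c .
\]
\end{defin}

\begin{lemma}\label{examples}
Bounded convex domains and bounded strongly pseudoconvex domains of class $C^2$ are admissible.
\end{lemma}

\begin{proof}
For convex $D$ we use an affine normalization in the manner of Frankel \cite{Fr91}. Take $\zeta=0$. The complex linear forms $\ell$ with $\operatorname{Re}\ell\le1$ on $D$ form a compact set with nonempty interior. Choose $\ell_1,\dots,\ell_n$ in this set with $|\det(\ell_1,\dots,\ell_n)|$ maximal. By Cramer's rule every form in the set is $\sum c_j\ell_j$ with $|c_j|\le1$. The Hahn--Banach theorem then gives $\{\sum|\ell_j|<1\}\subset D$. So the map $\varphi_\zeta=n^{-1/2}\big(\ell_j/(2-\ell_j)\big)_{j\le n}$ has the required properties.

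In the strongly pseudoconvex case, maps satisfying everything except possibly the Jacobian bound exist by \cite{DGZ16}. Let $|\varphi_\zeta(z)|<c/2$. The transformation rule and monotonicity of the Bergman kernel give $|J_\zeta(z)|^2\approx K(z,z)$, and $K(z,z)\approx\operatorname{dist}(z,bD)^{-n-1}$ by \cite{Ho65}. The points $z$ and $\zeta$ are at bounded Kobayashi distance, so their distances to $bD$ are comparable by \cite{BaBo00}. It remains to decrease $c$.
\end{proof}

Let $d_B$ be the Bergman distance and $E(z,R)$ its balls. Gradients are measured in the Bergman metric. Volumes $|E|$ and averages $\langle f\rangle_E$ refer to Lebesgue measure.

\begin{lemma}\label{geometry}
Let $D$ be admissible and $R>0$.
\begin{enumerate}
\item The Bergman metric is complete and comparable to the Kobayashi metric, and $\log K(z,z)$ has bounded gradient.
\item $|E(z,2R)|\lesssim_R|E(z,R)|$. For holomorphic $h$ and $s\ge1$, $|h(z)|^s\lesssim_R\langle|h|^s\rangle_{E(z,R)}$.
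\item There are $R_0,\rho>0$, independent of $\zeta$, such that on $E=E(\zeta,R_0)$ we have $|\varphi_\zeta|<\rho/2$, $|E|^{1/2}|J_\zeta|\approx1$, and
\[
\frac{J_\zeta(z)\overline{J_\zeta(w)}}{K(z,w)}=\sum_{\alpha,\beta}c^\zeta_{\alpha\beta}\,\varphi_\zeta(z)^\alpha\,\overline{\varphi_\zeta(w)^\beta},\qquad|c^\zeta_{\alpha\beta}|\lesssim\rho^{-|\alpha|-|\beta|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_\zeta$ be the Bergman kernel of $\varphi_\zeta(D)$, so that
\[
K(z,w)=J_\zeta(z)\,K_\zeta(\varphi_\zeta(z),\varphi_\zeta(w))\,\overline{J_\zeta(w)} .
\]
Compare the extremal problems for the kernel and the metric on $c\B\subset\varphi_\zeta(D)\subset\B$. This shows that on $\frac c2\B$ we have $K_\zeta(z,z)\approx1$ and $|K_\zeta(z,w)|\lesssim1$, and that the Bergman metric is comparable there to the Euclidean one. The same is true of the Kobayashi metric.

For small $R$, the set $\varphi_\zeta(E(\zeta,R))$ therefore lies between two balls about $0$ with radii comparable to $R$, and $|E(\zeta,R)|\approx R^{2n}|J_\zeta(\zeta)|^{-2}$. This gives completeness, and it gives (2) for small $R$. Since $d_B$ is a length metric, (2) extends to every $R$.

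The function $\log|J_\zeta\circ\varphi_\zeta^{-1}|$ is pluriharmonic with bounded oscillation on $c\B$. Cauchy estimates for it and for $K_\zeta$ bound the gradient of $\log K(z,z)$ at $\zeta$. They also show that $|K_\zeta|\gtrsim1$ on a fixed polydisc about $(0,0)$. The Taylor expansion of $1/K_\zeta$ there gives (3).
\end{proof}

\subsection{BMO and VMO Spaces}\label{bmo}
Let $D$ be admissible and $1\le q<\infty$. Put
\[
\MO^q_Rb(z)=\big\langle|b-\langle b\rangle_{E(z,R)}|^q\big\rangle_{E(z,R)}^{1/q}.
\]
We write $b\in\BMO^q$ if $\|b\|_{\BMO^q}=\sup_z\MO^q_Rb(z)$ is finite. We write $b\in\VMO^q$ if, in addition, $\MO^q_Rb(z)\to0$ as $z\to bD$. The following splitting is familiar from \cite{BBCZ90,Zh92}. The function $b_1$ is a Lipschitz version of the dyadic Berezin transform of \cite{HHLPW}.

\begin{lemma}\label{split}
Given $R>0$ and $b\in L^q_{\rm loc}(D)$, we can write $b=b_1+b_2$, with $b_1$ locally Lipschitz, so that for all $R'>0$ and $z\in D$,
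\begin{equation}\label{spliteq}
\|\nabla b_1\|_{L^\infty(E(z,R'))}+\langle|b_2|^q\rangle^{1/q}_{E(z,R')}\lesssim_{R,R'}\sup_{E(z,R+R')}\MO^q_Rb .
\end{equation}
\end{lemma}

\begin{proof}
Take a maximal $R/4$-separated set $\{z_i\}$ for $d_B$. Normalizing the functions $(R/2-d_B(\cdot,z_i))_+$ gives a uniformly Lipschitz partition of unity $\{\theta_i\}$ with bounded overlap. Let $c_i=\langle b\rangle_{E(z_i,R)}$, $b_1=\sum c_i\theta_i$ and $b_2=\sum(b-c_i)\theta_i$. The bound for $b_2$ follows from Lemma \ref{geometry}(2). For almost every $w$,
\[
\nabla b_1(w)=\sum_i\big(c_i-\langle b\rangle_{E(w,R/2)}\big)\nabla\theta_i(w).
\]
In each nonzero term $E(w,R/2)\subset E(z_i,R)$, so the coefficient is $O(\MO^q_Rb(z_i))$.
\end{proof}

The left side of \eqref{spliteq} controls $\MO^q_{R'}b(z)$. Hence $\BMO^q$ and $\VMO^q$ do not depend on the radius. By Lemma \ref{geometry}, Kobayashi balls give the same spaces.

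\section{Decoupling for Homogeneous Cones}

For $1<p<\infty$ put $\up=\min\{p,2\}$ and
\[
\sigma_k=\Big(\frac{m_k}2-\frac{m_k+1}p\Big)_+,\qquad\text{so that}\qquad\kappa_{m_k}(p)=\sigma_k+\frac{m_k}{\up}.
\]
All functions in this section are Schwartz functions, and all sums of functions are finite.

\begin{thm}\label{decoupling}
Let $1<p<\infty$ and $R,\eps>0$. Let $\Lambda\subset\{\xi\in\Gamma:\tr\xi\le1\}$ be separated, and let $f_\lambda$ have spectrum in $B(\lambda,R)$ for each $\lambda\in\Lambda$. Then
\[
\Big\|\sum_\lambda f_\lambda\Big\|_p\le C\Big(\sum_\lambda\big[\delta^{-\sigma-\eps}(\lambda)\,\|f_\lambda\|_p\big]^{\up}\Big)^{1/\up},
\]
where $C$ depends only on $\Gamma$, $p$, $R$ and $\eps$.
\end{thm}

We use the decoupling theorem for the paraboloid in the following form. It reduces to the usual one by splitting the index set into boundedly many sparse subfamilies.

\begin{thm}[Bourgain, Demeter \cite{BD15}]\label{BD}
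Let $2\le p<\infty$, $A\ge1$ and $0<\eta\le1$. For $w\in\eta\mathbb Z^N\cap[0,1)^N$, let $g_w$ be a function on $\R^{N+1}$ with spectrum in
\[
\big\{(u,s):\ |u-w|\le A\eta,\ \ \big|s-|u|^2\big|\le A\eta^2\big\}.
\]
Then, for every $\eps>0$,
\[
\Big\|\sum_wg_w\Big\|_p\le C_{N,p,A,\eps}\,\eta^{-(\frac N2-\frac{N+2}p)_+-\eps}\Big(\sum_w\|g_w\|_p^2\Big)^{1/2}.
\]
\end{thm}

For $N=2m_k$ the power of $\eta$ is $-2\sigma_k-\eps$. Inequalities of this type are preserved by invertible linear maps of the frequency space. For $p\ge2$ they also extend to \emph{cylinders}, that is, they persist when unrestricted frequency variables are added. To see this, freeze the dual variables, apply the inequality, and integrate using Minkowski's inequality.

\subsection{Decoupling One Row}
Let $r\ge2$, and split off the last block row:
\[
\xi=\begin{pmatrix}\xi'&u^\top\\u&sI\end{pmatrix},\qquad u\in W=\bigoplus_{k<r}V_{rk},\quad s\in\R .
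\]
The positive definite matrices $\xi'$ form a cone $\Gamma'$ of the same kind, with group $H'$ and with the same numbers $m_1,\dots,m_{r-1}$. We have $\delta_k(\xi)=\delta_k(\xi')$ for $k<r$, and $d(\xi',\eta')\le d(\xi,\eta)$.

By \eqref{axioms}, $W\xi'\subset W$, and $uu^\top=|u|^2I$ defines a Euclidean norm on $W\cong\R^{2m_r}$. For $\xi\in\Gamma$, right multiplication by $\xi'$ is a bijection of $W$, so $v=v(\xi)=u(\xi')^{-1}$ belongs to $W$. The last pivot is the Schur complement of $\xi'$. Thus
\begin{equation}\label{schur}
u=v\xi',\qquad s=\delta_r(\xi)+\langle v,u\rangle .
\end{equation}
Two kinds of elements of $H$ act simply in the coordinates $(\xi',v,\delta_r)$. For $w\in W$, $\rho>0$ and $t'\in H'$, block multiplication gives
\begin{align}
g_{w,\rho}=\begin{pmatrix}I&0\\w&\rho I\end{pmatrix}&:\ (\xi',v,\delta_r)\longmapsto(\xi',\ w+\rho v,\ \rho^2\delta_r),\label{affine}\\
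\diag(t',I)&:\ (\xi',v,\delta_r)\longmapsto(t'\cdot\xi',\ v(t')^{-1},\ \delta_r).\label{corner}
\end{align}
Both maps are linear in $\xi$, and the second one fixes $s$.

\begin{lemma}\label{row}
Let $2\le p<\infty$, $A\ge1$, $\eps>0$, and let $X\subset\Gamma'$ be compact. Let $0<h\le1$, and let $v_j\in W$ satisfy $|v_j|\le A$, with at most $A$ of the $v_j$ in any ball of radius $h$. Suppose that $f_j$ has spectrum in
\[
\{\xi\in\Gamma:\ \xi'\in X,\ \ |v(\xi)-v_j|\le Ah,\ \ \delta_r(\xi)\le Ah^2\}.
\]
Then
\[
\Big\|\sum_jf_j\Big\|_p\le C\,h^{-2\sigma_r-\eps}\Big(\sum_j\|f_j\|_p^2\Big)^{1/2},
\]
where $C$ depends only on $\Gamma$, $p$, $A$, $\eps$ and $X$.
\end{lemma}

\begin{proof}
If $W=0$, there are at most $A$ terms. So let $N=\dim W\ge1$. Let $\eta$ be the reciprocal of a large integer, to be chosen independently of $h$.

Cover $X$ by finitely many balls of radius $\eta^2$ centered in $X$, and take a smooth partition of unity in $\xi'$ subordinate to them. Its members are $L^p$ multipliers. At the cost of one factor depending on $\eta$, we may thus assume that $\xi'$ lies in a single such ball on all the spectra. We move the center of that ball to $I$ by \eqref{corner}. The element $t'$ used here lies in a compact set determined by $X$, so $A$ is replaced by a constant that does not depend on $\eta$. We now have
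\begin{equation}\label{close}
\|\xi'-I\|\le2\eta^2\qquad\text{on all the spectra.}
\end{equation}

Consider the nested grids of half-open cubes of side $\eta^i$ in $W$, $i\ge0$, and put $f_Q=\sum_{v_j\in Q}f_j$. Let $Q=w_0+[0,\rho)^N$ be such a cube with $\rho\eta\ge h$. Its children are
\[
Q_w=w_0+\rho\big(w+[0,\eta)^N\big),\qquad w\in\eta\mathbb Z^N\cap[0,1)^N .
\]
Apply $g_{w_0,\rho}^{-1}$ to the frequency space. By \eqref{affine}, the bound \eqref{close} is preserved, and on the new spectrum of $f_{Q_w}$ we have
\[
|v-w|\le(\sqrt N+A)\eta,\qquad0<\delta_r\le A\eta^2 .
\]
By \eqref{schur} and \eqref{close}, $|u-v|\le2\eta^2|v|$ and $s-|u|^2=\delta_r+\langle v-u,u\rangle$. Therefore
\[
|u-w|\le A'\eta,\qquad\big|s-|u|^2\big|\le A'\eta^2,
\]
with $A'$ independent of $\eta$, $h$ and $Q$. Theorem \ref{BD}, extended to cylinders in the $\xi'$ direction, gives
\begin{equation}\label{step}
\|f_Q\|_p\le C_1\eta^{-2\sigma_r-\eps/2}\Big(\sum_w\|f_{Q_w}\|_p^2\Big)^{1/2},
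\end{equation}
where $C_1$ is also independent of $\eta$, $h$ and $Q$. We fix $\eta$ so small that $C_1\le\eta^{-\eps/2}$.

Define $k\ge0$ by $\eta^{k+1}<h\le\eta^k$. Start from the boundedly many unit cubes that contain some $v_j$, and apply \eqref{step} $k$ times. The accumulated factor is at most $\eta^{-k(2\sigma_r+\eps)}\le h^{-2\sigma_r-\eps}$. Each cube of side $\eta^k$ contains $O_\eta(1)$ of the $v_j$, so the triangle inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{decoupling}}
First let $p\le2$. Choose $\theta\in C_c^\infty(\Gamma)$ equal to $1$ on $B(I,R)$, and put $\theta_\lambda(\xi)=\theta(t_\lambda^{-1}\cdot\xi)$. The map $(g_\lambda)\mapsto\sum\Op(\theta_\lambda)g_\lambda$ is bounded from $\ell^1(L^1)$ to $L^1$. By bounded overlap it is also bounded from $\ell^2(L^2)$ to $L^2$. Interpolation gives $\|\sum f_\lambda\|_p^p\lesssim\sum\|f_\lambda\|_p^p$. This suffices, since $\delta_k(\lambda)\le\tr\lambda\le1$.

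For $p>2$ we use induction on $r$, for all $R$ at once. If $r=1$, then $\sum_\lambda\delta_1(\lambda)^{2\eps}\lesssim1$, and the claim follows from the triangle and Cauchy--Schwarz inequalities. Let $r\ge2$.

\smallskip
\emph{Step 1: the first $r-1$ rows.} Choose a maximal separated subset $\Lambda'$ of $\{\lambda':\lambda\in\Lambda\}$. Partition $\Lambda$ into sets $\Lambda_\mu$, $\mu\in\Lambda'$, so that $d(\lambda',\mu)<1$ for $\lambda\in\Lambda_\mu$. On the spectrum of $G_\mu=\sum_{\lambda\in\Lambda_\mu}f_\lambda$ we have $d(\xi',\mu)<R+1$. Also $\tr\mu\le1$. The induction hypothesis, extended to cylinders in the $(u,s)$ direction, gives
\[
\Big\|\sum_\lambda f_\lambda\Big\|_p^2\lesssim\sum_{\mu\in\Lambda'}\ \prod_{k<r}\delta_k(\mu)^{-2\sigma_k-2\eps}\ \|G_\mu\|_p^2 .
\]
Since $\delta_k(\lambda)\approx\delta_k(\mu)$ for $k<r$ and $\lambda\in\Lambda_\mu$, it remains to prove that
\begin{equation}\label{lastrow}
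\|G_\mu\|_p\lesssim\Big(\sum_{\lambda\in\Lambda_\mu}\delta_r(\lambda)^{-2\sigma_r-2\eps}\|f_\lambda\|_p^2\Big)^{1/2},
\end{equation}
uniformly in $\mu$.

\smallskip
\emph{Step 2: normalization.} The element $\diag(t_\mu^{-1},I)$ preserves $d$, $s$ and $\delta_r$, however close $\mu$ is to the boundary of $\Gamma'$. So in proving \eqref{lastrow} we may assume that $\mu=I$ and that $s(\lambda)\le1$ for $\lambda\in\Lambda_\mu$. Then $\xi'$ stays in a fixed compact set $X\subset\Gamma'$ on all the spectra. Since $\lambda'\ge e^{-1}I$, \eqref{schur} gives $\delta_r(\lambda)\le1$ and $|v(\lambda)|^2\le e$.

\smallskip
\emph{Step 3: the last row.} For $h=1,\frac12,\frac14,\dots$ let
\[
\Lambda^h=\{\lambda\in\Lambda_\mu:\ h^2/4<\delta_r(\lambda)\le h^2\}.
\]
If $\lambda\in\Lambda^h$ and $|v(\lambda)-w|\le h$, then by \eqref{affine} the point $g_{w,h}^{-1}\cdot\lambda$ lies in the fixed compact set
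\[
\{\xi\in\Gamma:\ d(\xi',I)\le1,\ \ |v(\xi)|\le1,\ \ \tfrac14\le\delta_r(\xi)\le1\}.
\]
This has two consequences. As $\Lambda$ is separated, a ball of radius $h$ contains $v(\lambda)$ for only boundedly many $\lambda\in\Lambda^h$. Next, for $w=v(\lambda)$, the set $g_{w,h}^{-1}\cdot B(\lambda,R)$ lies in a fixed compact subset of $\Gamma$. Hence $|v(\xi)-v(\lambda)|\lesssim h$ and $\delta_r(\xi)\lesssim h^2$ on $B(\lambda,R)$. Lemma \ref{row} now yields
\[
\Big\|\sum_{\lambda\in\Lambda^h}f_\lambda\Big\|_p\lesssim h^{-2\sigma_r-\eps}\Big(\sum_{\lambda\in\Lambda^h}\|f_\lambda\|_p^2\Big)^{1/2}
\le h^\eps\Big(\sum_{\lambda\in\Lambda^h}\delta_r(\lambda)^{-2\sigma_r-2\eps}\|f_\lambda\|_p^2\Big)^{1/2}.
\]
Summing over $h$ gives \eqref{lastrow}. \qed

\medskip

We shall apply the theorem in the following form, which has no restriction on the trace.

\begin{cor}\label{global}
Let $1<p,q<\infty$, $\eps>0$, and $\alpha_k=\sigma_k+m_k(1/\up-1/q)_+$. If $\Lambda\subset\Gamma$ is separated and $f_\lambda$ has spectrum in $B(\lambda,2)$, then
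\[
\Big\|\sum_\lambda f_\lambda\Big\|_p^q\le C\sum_\lambda\delta^{-q\alpha-\eps}(\lambda)\,e^{\eps\tr\lambda}\,\|f_\lambda\|_p^q,
\]
with $C$ independent of $\Lambda$.
\end{cor}

\begin{proof}
Split $\Lambda$ into the parts where $\tr\lambda\le1$ and where $2^{j-1}<\tr\lambda\le2^j$, $j\ge1$. After a dilation by $2^{-j}$, Theorem \ref{decoupling} applies to the $j$-th part with an extra factor $2^{Cj}$. Summing in $j$ gives
\[
\Big\|\sum_\lambda f_\lambda\Big\|_p\lesssim\Big\|\big(\delta^{-\sigma-\eps}(\lambda)\,e^{\eps\tr\lambda}\|f_\lambda\|_p\big)_\lambda\Big\|_{\ell^\up}.
\]
If $q\le\up$, the $\ell^\up$ norm is at most the $\ell^q$ norm. Otherwise let $\vartheta=1/\up-1/q$. By Lemma \ref{gamma}(2), the sequence $e^{-\eps\tr\lambda}\prod_k\delta_k(\lambda)^{\vartheta m_k+\eps}$ has bounded norm in $\ell^{1/\vartheta}$, and we apply H\"older's inequality. In both cases the claim follows on renaming $\eps$.
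\end{proof}

\section{Boundedness of $P$: Proofs of Theorems \ref{tube} and \ref{symmetric}}

\subsection{Proof of Theorem \ref{tube}: sufficiency}
For a finitely supported sequence $h=(h_\lambda)_{\lambda\in\Lambda_*}$ of Schwartz functions, define
\[
\mathcal E_qh(t)=\sum_\lambda\Op\big(M^{\nu/q}_{t,\lambda}\big)h_\lambda,\qquad t\in H .
\]

\begin{prop}\label{synthesis}
If $q\,\kappa_m(p)<2m+1+\gamma$, then $\mathcal E_q$ is bounded from $\ell^q(L^p)$ to $L^q(H,d_Rt;L^p)$.
\end{prop}

\begin{proof}
We first check that the exponents in Corollary \ref{global} satisfy
\begin{equation}\label{exponents}
q\alpha_k<1+\gamma+m_k=\nu_k-m_k^*,\qquad1\le k\le r .
\end{equation}
If $q\le\up$, then $q\alpha_k=q\sigma_k\le2\sigma_k\le m_k$, and \eqref{exponents} holds because $\gamma>-1$. If $q>\up$, then $q\alpha_k=q\kappa_{m_k}(p)-m_k$. The function
\[
\mu\longmapsto q\kappa_\mu(p)-2\mu-1-\gamma
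\]
is convex. It is negative at $\mu=0$, and by hypothesis at $\mu=m$. So it is negative at $\mu=m_k$, which is \eqref{exponents}.

Fix $t\in H$. The linear map $\xi\mapsto t\cdot\xi$ carries $\Lambda_*$ to a separated set and $B(\lambda,2)$ to $B(t\cdot\lambda,2)$. Apply Corollary \ref{global} after this change of frequency variables, and then Lemma \ref{multiplier}. For $\eps\le1/20$ we get
\[
\|\mathcal E_qh(t)\|_p^q\lesssim\sum_\lambda\delta^{\nu-q\alpha-\eps}(t\cdot\lambda)\,e^{-\tr(t\cdot\lambda)/20}\,\|h_\lambda\|_p^q,
\]
uniformly in $t$. By \eqref{exponents} we can take $\eps$ so small that $\nu_k-q\alpha_k-\eps>m_k^*$ for all $k$. Now integrate with respect to $d_Rt$ and use Lemma \ref{gamma}(1).
\end{proof}

Assume \eqref{condition}. Proposition \ref{synthesis} applies to both $(p,q)$ and $(p',q')$. By duality, the operator
\[
\mathcal E_{q'}^*G=\Big(\int_H\Op\big(M^{\nu/q'}_{u,\lambda}\big)G(u)\,d_Ru\Big)_{\lambda\in\Lambda_*}
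\]
is bounded from $L^q(H,d_Rt;L^p)$ to $\ell^q(L^p)$. Put $UF(t)=\chi^{\nu/q}(t)F_{y_t}$. By \eqref{measure}, $U$ is a constant multiple of an isometry from $L^{p,q}_\gamma$ onto $L^q(H,d_Rt;L^p)$. Observe that
\[
\chi^{\nu/q}(t)\,\delta^\nu(u\cdot\xi)=\delta^{\nu/q}(t\cdot\xi)\,\delta^{\nu/q'}(u\cdot\xi)\,\chi^{\nu/q}(u).
\]
Inserting this identity and $\one_\Gamma=\sum\psi_\lambda^2$ in \eqref{formula}, we obtain
\begin{equation}\label{factor}
UP_\gamma=c_\gamma\,\mathcal E_q\,\mathcal E_{q'}^*\,U .
\end{equation}
To be precise, let $F\in C_c^\infty(T_\Omega)$ and let $\Psi$ be a finite partial sum of $\sum\psi_\lambda^2$. The correspondingly truncated identity gives $\|\Op(\Psi)P_\gamma F\|_{L^{p,q}_\gamma}\lesssim\|F\|_{L^{p,q}_\gamma}$, uniformly in $\Psi$. As $\Psi\uparrow\one_\Gamma$, these functions tend to $P_\gamma F$ in $L^{2,2}_\gamma$. Fatou's lemma and density show that $P_\gamma$ is bounded on $L^{p,q}_\gamma$. \qed

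\subsection{Proof of Theorem \ref{tube}: necessity}
Suppose that $P_\gamma$ is bounded on $L^{p,q}_\gamma$. By duality it is enough to prove the first inequality in \eqref{condition}. That inequality is automatic if $m=0$, so let $m>0$.

\begin{lemma}\label{converse}
Let $\Lambda$ be a finite separated set on which $\tr\lambda\le A$, and let $f_\lambda$ be Schwartz functions with spectra in $B(\lambda,1)$. Then
\[
\Big\|\sum_\lambda f_\lambda\Big\|_p^q\lesssim_A\sum_\lambda\delta^{-\nu}(\lambda)\,\|f_\lambda\|_p^q .
\]
\end{lemma}

\begin{proof}
The sets $Y_\lambda=\{t\in H:t\cdot\lambda\in B(I,\frac12)\}=Y_It_\lambda^{-1}$, $\lambda\in\Lambda$, are disjoint. Let
\[
a_\lambda(\xi)=c_\gamma\int_{Y_\lambda}\delta^\nu(t\cdot\xi)\,e^{-\tr(t\cdot\xi)}\,d_Rt .
\]
Then $a_\lambda(t_\lambda\cdot\eta)=a_I(\eta)$ is a fixed smooth positive function on $\Gamma$. Since the $t_\lambda$ are bounded, the substitution $\xi=t_\lambda\cdot\eta$ shows that the functions
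\[
h_\lambda=\Op\big(e^{\tr\xi}\phi_\lambda/a_\lambda\big)f_\lambda
\]
satisfy $\|h_\lambda\|_p\lesssim_A\|f_\lambda\|_p$.

Set $F_{y_t}=h_\lambda$ for $t\in Y_\lambda$, and $F=0$ elsewhere. By \eqref{measure}, $\|F\|^q_{L^{p,q}_\gamma}\approx\sum\delta^{-\nu}(\lambda)\|h_\lambda\|_p^q$. By \eqref{formula}, the holomorphic function $G=P_\gamma F$ has $G_{y_I}=\sum f_\lambda$. The mean value property and Minkowski's inequality give $\|G_{y_I}\|_p\lesssim\|G\|_{L^{p,q}_\gamma}$, and the lemma follows.
\end{proof}

Choose $k$ with $m_k=m$. By Lemma \ref{longest}, $\tau_k=m+1$ and $\nu_k=m+1+\gamma$. For $w\in\bigoplus_{j<k}V_{kj}\cong\R^{2m}$ and $\rho>0$, let $g_{w,\rho}\in H$ now denote the matrix that differs from $I$ only in its $k$-th block row, which is $(w,\rho I,0)$. These matrices satisfy $g_{w,\rho}\,g_{w',\rho'}=g_{w+\rho w',\rho\rho'}$. Given a large integer $M$, put
\[
\Lambda_j=\big\{g_{w,M^{-j}}\cdot I:\ w\in M^{1-j}\mathbb Z^{2m}\cap[0,1)^{2m}\big\},\qquad N_j=M^{2j},\qquad j\ge1 .
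\]
If $g$ and $g'$ are two distinct matrices used here, then $g^{-1}g'=g_{w,\rho}$ with $|\log\rho|\ge\log M$ or $|w|\ge M$. So $\bigcup_j\Lambda_j$ is separated once $M$ is large enough, and we fix such an $M$. The trace is bounded on this set, $\#\Lambda_j\approx N_j^m$, and $\delta^\beta=N_j^{-\beta_k}$ on $\Lambda_j$.

Write $\kappa=\kappa_m(p)$, and suppose that $q\kappa\ge2m+1+\gamma$. Let $\Lambda=\bigcup_{j\le L}\Lambda_j$. If $f_\lambda$ has spectrum in $B(\lambda,1)$ and $\|f_\lambda\|_p\approx N_j^{-\kappa}$ for $\lambda\in\Lambda_j$, then Lemma \ref{converse} gives
\begin{equation}\label{upper}
\Big\|\sum_\lambda f_\lambda\Big\|_p^q\lesssim\sum_{j\le L}N_j^{2m+1+\gamma-q\kappa}\le L .
\end{equation}
For each of the three possible values of $\kappa$ we contradict this as $L\to\infty$.

\smallskip
\emph{Case $\kappa=m/p$.} Here $q>p$. Translating the $f_\lambda$ far apart makes $\|\sum f_\lambda\|_p^p\approx\sum\|f_\lambda\|_p^p\approx L$. The left side of \eqref{upper} is then comparable to $L^{q/p}$.

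\smallskip
\emph{Case $\kappa=m/2$.} Here $q>2$. Take $f_\lambda(x)=\pm N_j^{-m/2}e^{i\langle x,\lambda\rangle}f(x)$, where $\|f\|_p=1$ and $f$ has spectrum in a sufficiently small ball about $0$. By Khintchine's inequality, some choice of signs makes the left side of \eqref{upper} at least $cL^{q/2}$.

\smallskip
\emph{Case $\kappa=m-(m+1)/p$.} Fix $f$ with spectrum in $B(I,1)$ and $f(0)=1$. Take $f_\lambda(x)=N_j^{-m}f(t_\lambda^*x)$, where $t_\lambda^*$ is the transpose of $\xi\mapsto t_\lambda\cdot\xi$. This map has determinant $N_j^{-(m+1)}$, so $\|f_\lambda\|_p\approx N_j^{-\kappa}$. The sum has spectrum in a fixed bounded set, and its value at $0$ is comparable to $L$. By Bernstein's inequality the left side of \eqref{upper} is at least $cL^q$.

\smallskip
This proves that \eqref{condition} is necessary. Finally, let $\gamma=0$ and $p=q\ge2$. Then $p'\kappa_m(p')=m$, and \eqref{condition} becomes $p<\min\{4+2/m,\,3+2/m\}$. This is the last assertion of the theorem. \qed

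\subsection{Proof of Theorem \ref{symmetric}}
We first pass to Siegel domains. Let $\Phi:\C^N\times\C^N\to\C^n$ be Hermitian, with $\Phi(\zeta,\zeta)\in\overline\Omega\setminus\{0\}$ for $\zeta\ne0$, and let
\[
S=\{(z,\zeta)\in\C^n\times\C^N:\ \operatorname{Im}z-\Phi(\zeta,\zeta)\in\Omega\}.
\]

\begin{prop}\label{siegel}
If $\Omega$ is homogeneous and $p^*<3+2/m$, then the Bergman projection $P_S$ is bounded on $L^p(S)$.
\end{prop}

\begin{proof}
We use the coordinates $x=\operatorname{Re}z$, $y=\operatorname{Im}z-\Phi(\zeta,\zeta)$ and $\zeta$, which preserve Lebesgue measure. For $\xi\in\Gamma$ the Hermitian form $\Phi_\xi=\langle\Phi,\xi\rangle$ is positive definite. A function in $L^2(S)$ is holomorphic exactly when its Fourier transform in $x$ has the form
\[
\one_\Gamma(\xi)\,e^{-\langle y,\xi\rangle}\,e^{-\Phi_\xi(\zeta,\zeta)}g(\xi,\zeta),\qquad g\text{ entire in }\zeta .
\]
Hence $P_S=P_0\Pi$. Here $P_0$ is the projection of the tube, acting in $(x,y)$. The operator $\Pi$ acts at frequency $\xi\in\Gamma$ as the Fock projection in $\zeta$, whose kernel is
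\[
(2/\pi)^N\det\Phi_\xi\,\exp\big(-\Phi_\xi(\zeta-\zeta',\zeta-\zeta')+2i\operatorname{Im}\Phi_\xi(\zeta,\zeta')\big).
\]

Let $\theta\in C_c^\infty(B(I,3))$ equal $1$ on $B(I,2)$, let $\theta_\lambda(\xi)=\theta(t_\lambda^{-1}\cdot\xi)$, and let $\Pi_\lambda=\Op(\theta_\lambda)\Pi$. In the variables $(x,\zeta)$ this operator has kernel $k_\lambda(x-x'+2\operatorname{Im}\Phi(\zeta,\zeta'),\zeta-\zeta')$, where
\[
k_\lambda(x,\zeta)=c\int e^{i\langle x,\xi\rangle}\,\theta_\lambda(\xi)\,\det\Phi_\xi\ e^{-\Phi_\xi(\zeta,\zeta)}\,d\xi .
\]
Its norm on $L^p$ is therefore at most $\|k_\lambda\|_1$.

This $L^1$ norm is unaffected by linear changes of $\xi$ and $\zeta$, so to estimate it we may assume $\lambda=I$ and $\Phi_I(\zeta,\zeta)=|\zeta|^2$. Positivity then gives $|\Phi_\xi(\zeta,\zeta)|\le\|\xi\|\,|\zeta|^2$ for all $\xi\in V$, and $\Phi_\xi(\zeta,\zeta)\ge e^{-3}|\zeta|^2$ on $B(I,3)$. Integration by parts yields $|k_\lambda|\lesssim(1+|x|)^{-n-1}e^{-c|\zeta|^2}$, with constants that do not depend on $\Phi$. Thus the $\Pi_\lambda$ are uniformly bounded on $L^p$.

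As in \eqref{factor}, we have $UP_S=c_0\,\mathcal E_p\,\diag(\Pi_\lambda)\,\mathcal E^*_{p'}\,U$. The operators $\mathcal E_p$ and $\mathcal E_{p'}^*$ act with $\zeta$ fixed. They are bounded by Proposition \ref{synthesis}, with $q=p$, and Fubini's theorem.
\end{proof}

Now let $D$ be as in Theorem \ref{symmetric}. By the theorem of Kor\'anyi and Wolf \cite{KW65}, a rational map $\mathcal C$, the Cayley transform, takes $D$ biholomorphically onto a Siegel domain $S$ over an irreducible symmetric cone with $m=a(r-1)/2$. Thus $p_D=3+2/m$. The Jacobian of $\mathcal C$ is a quotient $Q_1/Q_2$ of polynomials that do not vanish at $0$.

Let $p^*<p_D$ and $z_0,w_0\in\overline D$. For all but finitely many $\omega$ on the unit circle, $Q_1Q_2$ is nonzero at both $\omega z_0$ and $\omega w_0$. Fix such an $\omega$. There are neighborhoods $O$ of $z_0$ and $O'$ of $w_0$ on which the biholomorphism $z\mapsto\mathcal C(\omega z)$ of $D$ onto $S$ has Jacobian bounded above and below in modulus. By the transformation rule for Bergman projections and Proposition \ref{siegel}, $\one_OP\one_{O'}$ is bounded on $L^p(D)$. Since $\overline D\times\overline D$ is compact, we can partition $D$ into finitely many Borel sets $D_i$ so that each $D_i\times D_j$ lies in some such $O\times O'$. Hence $P=\sum_{i,j}\one_{D_i}P\one_{D_j}$ is bounded on $L^p(D)$.

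Conversely, let $D$ be of tube type and let $P$ be bounded on $L^p(D)$. Then $S=T_\Omega$. In the associated Jordan algebra, with unit $\mathbf e$, we have $\mathcal C^{-1}(w)=(w-i\mathbf e)(w+i\mathbf e)^{-1}$; see \cite[Chapter X]{FK94}. This map is biholomorphic near $w=0$. So $\one_OP_0\one_O$ is bounded on $L^p(T_\Omega)$ for some ball $O$ about $0$. As $P_0$ commutes with dilations, its norm does not depend on the radius of $O$. Hence $P_0$ is bounded, and Theorem \ref{tube} gives $p^*<p_D$. \qed

\section{Boundedness and Compactness of $[b,P]$: Proof of Theorem \ref{commutator}}

Let $D$ and $p$ be as in Theorem \ref{commutator}. By duality and interpolation, $P$ is bounded on $L^p$ and on $L^{p'}$. The commutator is initially defined, for bounded $f$ of compact support, by
\[
[b,P]f(z)=\int_D\big(b(z)-b(w)\big)K(z,w)f(w)\,dV(w).
\]

\subsection{Lipschitz Symbols}
We combine the resolvent argument of Combes and Thomas \cite{CT73} with the conjugation method of Coifman, Rochberg and Weiss \cite{CRW76}.

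\begin{prop}\label{lipschitz}
If $b$ is Lipschitz for $d_B$, then $\|[b,P]\|_{L^p\to L^p}\lesssim\|\nabla b\|_\infty$.
\end{prop}

\begin{proof}
We may assume that $b$ is real and $\|\nabla b\|_\infty\le1$. By truncation and Fatou's lemma we may also assume that $b$ is bounded.

We use the theorem of Donnelly--Fefferman and Gromov \cite{DF83,Gr91}: if the K\"ahler form of a complete K\"ahler manifold of complex dimension $n$ is the differential of a bounded form, then the Laplacian is bounded below by a positive constant on $L^2$ forms of degree different from $n$. By Lemma \ref{geometry}(1), this applies to the Bergman metric.

Consider the self-adjoint operator $\mathcal D=\bar\partial+\bar\partial^*$ on $\bigoplus_kL^2_{(n,k)}$. Its square is at least some $c_1^2>0$ on the summands with $k\ge1$. On the summand with $k=0$, the nonzero spectrum of $\bar\partial^*\bar\partial$ is contained in the spectrum of $\mathcal D^2$ on $(n,1)$-forms. Thus $0$ is the only point of the spectrum of $\mathcal D$ in $(-c_1,c_1)$. Under the identification of $L^2_{(n,0)}$ with $L^2(D)$, the kernel of $\mathcal D$ is $A^2(D)$.

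For real $t$, multiplication by $e^{tb}$ preserves the domain of $\mathcal D$, and $e^{tb}\mathcal De^{-tb}=\mathcal D+tB$ with $\|B\|\le C_n$. If $|t|\le t_0=c_1/(4C_n)$, then on $(n,0)$-forms
\[
e^{tb}Pe^{-tb}=\frac1{2\pi i}\oint_{|z|=c_1/2}(z-\mathcal D-tB)^{-1}\,dz .
\]
This operator has norm at most $2$ on $L^2$.

If $p\ne2$, then $p$ lies strictly between $2$ and one of the exponents $s$, $s'$, at which $P$ is bounded. Interpolation with change of measure \cite{SW58} gives $t_1>0$, independent of $b$, such that
\[
\|e^{tb}Pe^{-tb}\|_{L^p\to L^p}\lesssim1\qquad\text{for real }t\text{ with }|t|\le t_1 .
\]
For $p=2$ take $t_1=t_0$. The bound extends to complex $t$ with $|t|\le t_1$, since the imaginary part contributes unimodular factors. Cauchy's inequality now bounds the derivative at $t=0$, which is $[b,P]$.
\end{proof}

\subsection{Proof of Theorem \ref{commutator}: sufficiency}
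Put $q=p^*$ and $\|g\|_\sharp=\sup_z\langle|g|^q\rangle^{1/q}_{E(z,1)}$. For holomorphic $h$, Lemma \ref{geometry}(2) and Fubini's theorem give
\[
\int_D|gh|^p\,dV\lesssim\int_D|h(w)|^p\,\langle|g|^p\rangle_{E(w,1)}\,dV(w)\le\|g\|_\sharp^p\,\|h\|_p^p .
\]
The same holds with $p'$ in place of $p$. Since $[g,P]=gP-(\bar gP)^*$, we conclude that
\begin{equation}\label{carleson}
\|[g,P]\|_{L^p\to L^p}\lesssim\|g\|_\sharp .
\end{equation}
Let $b\in\BMO^q$, and write $b=b_1+b_2$ as in Lemma \ref{split}. Proposition \ref{lipschitz} and \eqref{carleson} give $\|[b,P]\|_{L^p\to L^p}\lesssim\|b\|_{\BMO^q}$.

Now let $b\in\VMO^q$; we may assume that $b$ is real. If $g\in L^q$ has compact support, then $gP$ is compact on $L^p$ and $\bar gP$ is compact on $L^{p'}$, by Montel's theorem. So $[g,P]$ is compact. We approximate $[b,P]$ by such operators.

Fix $z_0\in D$ and $\eps>0$. By \eqref{spliteq} there is a ball $E=E(z_0,R_1)$ such that $|\nabla b_1|\le\eps$ off $E$ and $\|b_2\one_{D\setminus E}\|_\sharp\le\eps$. Put
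\[
\theta=2\eps\,\big(d_B(\cdot,z_0)-R_1\big)_+,\qquad\tilde b_1=\max\{-\theta,\min\{b_1,\theta\}\}.
\]
Then $\|\nabla\tilde b_1\|_\infty\le2\eps$. Since $|b_1|\le C_\eps+\eps\,d_B(\cdot,z_0)$, we have $\tilde b_1=b_1$ outside a compact set. Hence $g=b_1-\tilde b_1+b_2\one_E$ belongs to $L^q$ and has compact support. By Proposition \ref{lipschitz} and \eqref{carleson}, $\|[b-g,P]\|_{L^p\to L^p}\lesssim\eps$. So $[b,P]$ is compact. \qed

\subsection{Proof of Theorem \ref{commutator}: necessity}
We divide by the kernel locally, following Janson \cite{Ja78}. Let $E=E(\zeta,R_0)$ be as in Lemma \ref{geometry}(3). For $z\in E$, the expansion of $1/K$ gives
\[
b(z)-\langle b\rangle_E=\sum_{\alpha,\beta}c^\zeta_{\alpha\beta}\,\frac{\varphi_\zeta(z)^\alpha}{|E|^{1/2}J_\zeta(z)}\ [b,P]\bigg(\frac{\one_E\,\overline{\varphi_\zeta^\beta}}{|E|^{1/2}\,\overline{J_\zeta}}\bigg)(z).
\]
Taking $L^p$ averages over $E$, we obtain
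\begin{equation}\label{testing}
\MO^p_{R_0}b(\zeta)\lesssim\sum_\beta2^{-|\beta|}\,\big\|[b,P]f_{\zeta,\beta}\big\|_p
\end{equation}
for certain functions with $|f_{\zeta,\beta}|\le|E|^{-1/p}\one_E$. Hence $\|b\|_{\BMO^p}\lesssim\|[b,P]\|_{L^p\to L^p}$.

As $\zeta\to bD$, the ball $E$ leaves every compact subset of $D$, so each $f_{\zeta,\beta}$ tends weakly to $0$ in $L^p$. If $[b,P]$ is compact, dominated convergence in \eqref{testing} gives $b\in\VMO^p$. The same arguments apply to the adjoint $-[\bar b,P]$ on $L^{p'}$. One of $p$ and $p'$ equals $p^*$, so the theorem follows. \qed

\subsection{Proof of Corollary \ref{final}}
The domain $D$ is convex, hence admissible by Lemma \ref{examples}. If $p^*<p_D$, Theorem \ref{symmetric} provides the exponent $s$ required in Theorem \ref{commutator}.

Let $D$ be of tube type, and suppose that $[b,P]$ is bounded on $L^p$ for every $b\in L^\infty(D)$. By the closed graph theorem its norm is at most $C\|b\|_\infty$. Take $b_j(z)=e^{ij\operatorname{Re}z_1}$, and let $f$ be bounded with compact support. By the Riemann--Lebesgue lemma $P(b_jf)\to0$ pointwise, so $|[b_j,P]f|\to|Pf|$ pointwise. Fatou's lemma gives $\|Pf\|_p\le C\|f\|_p$. Theorem \ref{symmetric} then forces $p^*<p_D$. \qed

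\end{document}
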